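\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathsf P}
\newcommand{\EE}{\mathsf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathsf H}
\newcommand{\fe}{\mathsf f}
\newcommand{\bg}{\boldsymbol\gamma}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title[Self-attracting walk and the Flory--Huggins point]{Self-attracting self-avoiding walk\\ and the Flory--Huggins point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the standard lattice model of a polymer in a poor solvent: nearest-neighbour self-avoiding walk on $\Z^d$, with a reward $e^\beta$ for each contact. Flory--Huggins theory predicts a collapse at $2d\beta=1$. We confirm this threshold as $d\to\infty$. If $2d\beta\le1-\eps$ and $d\ge d_0(\eps)$, the partition function grows purely exponentially and the walk converges to Brownian motion. For every value of $2d\beta$ the free energy converges to the Flory--Huggins formula, which is singular at $2d\beta=1$. Beyond that point the walk fills the surroundings of its monomers at the predicted positive density. The main tool is a lace expansion in an arbitrary frozen environment, controlled by an explicit supersolution.
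\end{abstract}

\maketitle

\section{Introduction}

\subsection{Model definition}

Write $x\sim y$ if $x$ and $y$ are nearest neighbours in $\Z^d$. Let $\Gamma_n$ be the set of $n$-step nearest-neighbour self-avoiding walks that start at the origin $o$. A \emph{contact} of a walk $\omega$ is a pair of times $i<j-1$ with $\omega_i\sim\omega_j$, and $m(\omega)$ is the number of contacts. For $\beta\ge0$ the \emph{interacting self-avoiding walk} is the law
\[
 \PP_{n,\beta}(\omega)=\frac{e^{\beta m(\omega)}}{Z_n(\beta)},\qquad
 Z_n(\beta)=\sum_{\omega\in\Gamma_n}e^{\beta m(\omega)}
\]
on $\Gamma_n$. The model goes back to Orr \cite{Orr}. It is expected to be an extended coil for small $\beta$ and a dense globule for large $\beta$, with a second-order transition at the \emph{theta point} in between; see \cite{dG,TJOW} and \cite[Chapter~6]{dH}. Let $\fe^+_d(\beta)$ and $\fe^-_d(\beta)$ be the upper and lower limits of $n^{-1}\log Z_n(\beta)$. Throughout,
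\[
 q=2d,\qquad \lambda=q\beta .
\]

\subsection{The Flory--Huggins prediction}

Suppose that the walk gradually fills a large region up to density $\rho$, and ignore all correlations. When the density is $s$, a step has $q(1-s)$ choices and earns a reward $e^{\lambda s}$. The free energy per step should thus be $\log q+\Psi_\lambda(\rho)$, where
\begin{equation}\label{eq:Psi}
 \Psi_\lambda(\rho)=\frac1\rho\int_0^\rho\big(\lambda s+\log(1-s)\big)\,ds
 =\frac{\lambda\rho}2-1-\frac{(1-\rho)\log(1-\rho)}\rho .
\end{equation}
This is the computation of Flory and Huggins \cite{Flory,Huggins}, whose parameter $\chi$ is our $\lambda/2$. The expansion $\Psi_\lambda(\rho)=\frac12(\lambda-1)\rho-\sum_{j\ge2}\rho^j/(j(j+1))$ shows that $\Psi_\lambda$ is strictly concave on $[0,1]$. Let $\rho_\lambda$ be its maximiser, and put
\[
 \Phi(\lambda)=\max_{0\le\rho\le1}\Psi_\lambda(\rho).
\]
If $\lambda\le1$ then $\rho_\lambda=0$ and $\Phi(\lambda)=0$. If $\lambda>1$ then $\rho_\lambda$ is the positive root of
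\[
 \log(1-\rho)+\rho+\tfrac12\lambda\rho^2=0 .
\]
The function $\Phi$ is continuously differentiable with $\Phi'(\lambda)=\rho_\lambda/2$, and $\Phi(\lambda)\sim\frac38(\lambda-1)^2$ as $\lambda\downarrow1$. The predicted theta point is therefore $\beta=1/2d$.

\subsection{Lack of repulsion}

For $\beta=0$, forgetting the interaction between two parts of a walk can only increase its weight. This fact underlies the lace expansion analysis of self-avoiding walk, and it is false for every $\beta>0$.

Hammond and Helmuth \cite{HH}, working with a reward for adjacent parallel edges, showed that repulsion survives \emph{on average} when the attraction is weak. They pay for each reward by a local modification that adds two steps to the walk. The attraction must then be at most of the order of the square of a step probability, which is $d^{-2}$ for nearest-neighbour steps. Near $\beta=1/2d$ attraction and repulsion cancel to leading order, and an argument that loses even a constant factor in comparing them cannot succeed.

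\section{Results}

\subsection{The extended phase}

Our first theorem covers the whole of the predicted extended phase, apart from an arbitrarily small fraction of it.

\begin{theorem}\label{thm:coil}
Let $\eps\in(0,1)$. There is a $d_0(\eps)$ such that, for $d\ge d_0$ and $0\le\beta\le(1-\eps)/2d$, there are constants
\[
 \mu=2d-1+O(1/d),\qquad \alpha=1+O(1/d),\qquad D=1+O(1/d)
\]
for which the following hold as $n\to\infty$.
\begin{enumerate}
\item $Z_n(\beta)\sim\alpha\mu^n$ and $\EE_{n,\beta}|\omega_n|^2\sim Dn$.
\item The linearly interpolated path $\big(\sqrt{d/(Dn)}\,\omega_{nt}\big)_{t\in[0,1]}$ converges in law, in the uniform topology, to standard Brownian motion.
\item $\limsup n^{-1}\EE_{n,\beta}\,m(\omega)=O(1/d)$.
\end{enumerate}
The implicit constants depend only on $\eps$.
\end{theorem}

\subsection{The free energy and the dense phase}

The next two theorems show that the behaviour of the walk changes at $\lambda=1$.

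\begin{theorem}\label{thm:FH}
For every $\lambda\ge0$ and both choices of sign,
\[
 \lim_{d\to\infty}\Big(\fe^\pm_d\big(\tfrac\lambda{2d}\big)-\log2d\Big)=\Phi(\lambda).
\]
\end{theorem}

Let $Pf(x)=q^{-1}\sum_{y\sim x}f(y)$, and let $S$ be the set of vertices of $\omega$. Then $P^r\one_S(x)$ is the density of the polymer seen by an $r$-step simple random walk from $x$.

\begin{theorem}\label{thm:dense}
Let $\lambda>0$, $\eta>0$ and $r\ge1$. If $d$ is large and $\beta=\lambda/2d$, then
\[
 \Big|\frac{m(\omega)}{dn}-\rho_\lambda\Big|\le\eta
 \qquad\text{and}\qquad
 \Big|\frac1{n+1}\sum_{x\in S}P^r\one_S(x)-\rho_\lambda\Big|\le\eta
\]
except on an event whose $\PP_{n,\beta}$-probability is exponentially small in $n$.
\end{theorem}

The number of contacts per monomer is thus $O(1/d)$ for $\lambda<1$, and of order $d$ for $\lambda>1$.

\subsection{Repulsion on average}\label{sec:repulsion}

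A \emph{memory} is a finite set $A\subset\Z^d$. We think of it as frozen polymer, which the walk must avoid and with which it makes contacts. Put
\[
 \theta_A=P\one_A,\qquad u_A(x)=\one_{\{x\notin A\}}\,e^{\lambda\theta_A(x)} .
\]
For $z\ge0$ and a nearest-neighbour walk $\omega$ with $|\omega|$ steps and final vertex $\bar\omega$, let
\begin{equation}\label{eq:weights}
 w(\omega)=\Big(\frac zq\Big)^{|\omega|}e^{\beta m(\omega)}\one_{\{\omega\text{ self-avoiding}\}},\qquad
 w_A(\omega)=w(\omega)\prod_{i=0}^{|\omega|}u_A(\omega_i).
\end{equation}
The \emph{two-point function with memory $A$} is the positive operator
\[
 G_Af(x)=\sum_{\omega:\,\omega_0=x}w_A(\omega)f(\bar\omega).
\]
The susceptibility is $\chi(z)=G_\emptyset1=\sum_n(z/q)^nZ_n(\beta)$, and $z_c$ is its radius of convergence. Let $\chi^*(z)=\sup_{A,x}G_A1(x)$. The next theorem identifies $\lambda=1$ as the threshold for repulsion on average, a qualitative property of the model in a fixed dimension.

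\begin{theorem}\label{thm:repulsion}
\leavevmode
\begin{enumerate}
\item Under the hypotheses of Theorem~\ref{thm:coil}, $\chi^*(z)\le(1+O(1/d))\chi(z)$ for $1-\eps/8\le z<z_c$.
\item If $\lambda>1$ and $d$ is large, then $\chi^*(z)=\infty$ for some $z<z_c$.
\end{enumerate}
\end{theorem}

\subsection{Main idea}

If a fraction $\theta$ of the neighbours of a site is occupied, a walk at that site earns $e^{\lambda\theta}$ and loses a fraction $\theta$ of its continuations. For $\lambda\le1$ the loss is the larger effect:
\begin{equation}\label{eq:onestep}
 e^{\lambda\theta}(1-\theta)\le e^{-(1-\lambda)\theta}.
\end{equation}
This controls the walk when $z<1$. But $z_c>1$, and the excess has to be absorbed by the walk's interaction with itself. We need to know that no memory can disturb this exact balance.

To see this we carry out a lace expansion for $G_A$, for all $A$ at once. It gives an operator $L_A$ with $G_AL_A=I$. This operator is not translation invariant and has no maximum principle. However, $G_A$ is positive by definition, so $L_Ah\ge g$ implies $G_Ag\le h$. It is therefore enough to exhibit a supersolution $h$.

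The slack in \eqref{eq:onestep} is available only next to $A$, while the effect of $A$ on the lace expansion coefficients is felt at all distances. We build into $h$ a small corrector that moves slack from the boundary of $A$ to where it is needed. The resulting bounds on $G_A$ are uniform in $A$. They can be fed back into the diagrams, because each line of a diagram sees the preceding line only as an addition to its memory.

The proof of Theorem~\ref{thm:FH} is independent of this. The upper bound compares the walk with a growth process that has been told, at negligible cost, the final local densities. The lower bound counts systems of disjoint cycles by means of a permanent, and joins the cycles using two spare dimensions.

\subsection{Discussion}

For $\beta=0$, Theorem~\ref{thm:coil} is due to Slade \cite{Slade87,Slade89}, following Brydges and Spencer \cite{BS}, and Hara and Slade \cite{HS} extended it to all $d\ge5$. For $\beta>0$ the closest results are those of Ueltschi \cite{Ueltschi} and of Hammond and Helmuth \cite{HH}. Ueltschi proved diffusive behaviour in $d\ge5$ for weak contact attraction and smooth step distributions of infinite range. Den Hollander \cite[Section~4.8]{dH} asked for weaker hypotheses on the steps. In response, \cite{HH} obtained the decay of the critical two-point function for bounded spread-out steps and weak attraction between parallel edges. Weakly self-avoiding walk with a small attraction in $d=4$ is treated in \cite{BSW}. None of these results applies to the nearest-neighbour model or approaches the theta point. The recent general method of \cite{DMPS} assumes an inequality that, for self-avoiding walk, comes from repulsion.

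Collapse transitions have been established for partially directed and prudent walks \cite{CNP,PT}, and the tricritical phase diagram is known for a polymer on the complete graph \cite{BSl}. Theorem~\ref{thm:FH} is a polymer counterpart of results on the mean-field limit of spin systems, such as \cite{KS}.

Several ingredients are borrowed. Walks with a memory and repulsion on average come from \cite{HH}, and the idea of offsetting contacts by lost continuations is already in \cite{Ueltschi}. The expansion is of the inclusion--exclusion type in \cite[Section~5.1]{MS}, and the continuity argument is that of \cite{Slade87}. Lemma~\ref{lem:deconv} is a dimension-free relative of the deconvolution in \cite{BHK}. In Section~\ref{sec:FH}, the growth process is a variant of the kinetic growth walk \cite{MJCS}, and the encoding of densities by a random sample is in the manner of Sapozhenko \cite{Sap}.

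We end with what is not proved. The dimension must be large, and a window $|\lambda-1|<\eps$ is left open. The singularity at $\lambda=1$ is a singularity of the limit $d\to\infty$. For fixed $d$ we do not show that the free energy is non-analytic, or that the dense polymer of Theorem~\ref{thm:dense} forms a single globule of diameter of order $n^{1/d}$.

\section{Initial definitions, walks with a memory}\label{sec:memory}

\subsection{Conventions}

Walks take nearest-neighbour steps. The concatenation of $\gamma$ with a walk $\omega$ starting at $\bar\gamma$ is $\gamma\circ\omega$, and $\gamma^\circ=\{\gamma_i:i<|\gamma|\}$. The Euclidean norm is $|x|$, and $\jb x=(1+|x|^2)^{1/2}$.

In Sections~\ref{sec:memory}--\ref{sec:coil} we fix $\eps$ and assume that $\lambda\le1-\eps$, that $z\le2$, and that $d$ is large in terms of $\eps$. Constants $C$ depend only on $\eps$, unless stated otherwise. We often use that $u_{A\cup B}=u_Au_B$ for disjoint $A$ and $B$, and that
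\begin{equation}\label{eq:u}
 1\le u_A\le e\ \text{ off }A,\qquad |u_A-1|\le\one_A+2\theta_A .
\end{equation}

\subsection{Cutting a walk}

Sorting the contacts of a concatenation gives
\begin{equation}\label{eq:concat}
 w(\gamma\circ\omega)=w(\gamma)\,w(\omega)\prod_{t\ge1}u_{\gamma^\circ}(\omega_t).
\end{equation}
With \eqref{eq:u} this implies
\begin{equation}\label{eq:cut}
 w_A(\gamma\circ\omega)\le w_A(\gamma)\,w_{A\cup\gamma^\circ}(\omega).
\end{equation}
For $f\ge0$ let $\GG f(x)=\sup_AG_Af(x)$. The map $\GG$ is monotone and sublinear, and it commutes with translations. Let $f,g\ge0$. Cutting at one marked time, or at $j$ ordered marked times, we get
\begin{gather}
 \sum_{\omega:\,\omega_0=x}w_A(\omega)\sum_if(\omega_i)\,g(\bar\omega)\le\GG(f\,\GG g)(x),\label{eq:mark}\\
 \sum_{\omega:\,\omega_0=x}w_A(\omega)\binom{|\omega|+j}{j}g(\bar\omega)\le\GG^{j+1}g(x).\label{eq:time}
\end{gather}

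\subsection{Test functions}

For $s\in\{0,2,\dots,40\}$ and $R\ge1$ let $\varphi_R(x)=(R^2+|x|^2)^{-s/2}$. We suppress $s$ from the notation. The triangle inequality gives
\begin{equation}\label{eq:shift}
 \varphi_R(x+y)\le(1+|y|/R)^s\varphi_R(x).
\end{equation}

\begin{lemma}\label{lem:test}
There is an $M=M(\eps)$ such that $P\varphi_R\le\varphi_R$ and $P(\varphi_R^2)\le\varphi_R^2$ for all $R\ge M$, and such that $\varphi=\varphi_M$ satisfies
\begin{gather}
 \theta_A\,\varphi\le(1+\eps/4)P(\one_A\varphi)\quad\text{for all }A,\label{eq:flat}\\
 (1-P)\varphi\ge\tfrac12M^{-42}\jb\cdot^{-s-2}\quad\text{if }s>0.\label{eq:super}
\end{gather}
\end{lemma}

\begin{proof}
Let $X=R^2+|x|^2$ and $1\le p\le40$. A step changes $X$ by $1\pm2x_i$, which is at most $X/2$ in size if $R\ge6$. This change has mean $1$ and mean square $1+4|x|^2/d$. By Taylor's theorem,
\[
 P(X^{-p})\le X^{-p}-pX^{-p-1}+C_pX^{-p-1}(R^{-2}+4/d)\le X^{-p}-\tfrac12X^{-p-1}
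\]
when $R$ and $d$ are large. This proves everything except \eqref{eq:flat}, which follows from \eqref{eq:shift} once $(1+1/M)^{40}\le1+\eps/4$.
\end{proof}

\subsection{The bootstrap hypothesis}

Set $z_0=1-\eps/8$ and $K_0=16M^{42}$.

\begin{definition}
We say that $\HH(K)$ holds at $z$ if $\chi^*(z)<\infty$ and
\[
 \GG\jb\cdot^{-s-2}\le K\jb\cdot^{-s}\qquad\text{for }s=2,4,\dots,40 .
\]
\end{definition}

If $\HH(K)$ holds at $z$, it holds at all smaller values of $z$.

\begin{lemma}\label{lem:start}
$\HH(K_0)$ holds at $z_0$.
\end{lemma}

\begin{proof}
Let $g=\varphi-z_0P\varphi\ge0$, and let $G_A^{n}$ be the part of $G_A$ due to walks with fewer than $n$ steps. We show by induction on $n$ that $G^n_Ag\le\one_{A^c}\varphi$ for all $A$. This is trivial for $n=0$. Cutting off the first step gives
\[
 G^{n+1}_Ag(x)\le u_A(x)\Big(g(x)+\frac{z_0}q\sum_{y\sim x}G^n_{A\cup\{x\}}g(y)\Big)
 \le u_A(x)\big(\varphi-z_0P(\one_A\varphi)\big)(x).
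\]
By \eqref{eq:flat}, $z_0P(\one_A\varphi)\ge\lambda\theta_A\varphi$. Since $e^t(1-t)\le1$, the induction advances. Now $g=\eps/8$ if $s=0$, and $g\ge(1-P)\varphi$ if $s>0$. The lemma follows from \eqref{eq:super}.
\end{proof}

\begin{lemma}\label{lem:open}
If $\HH(K_0)$ holds at $z$, then $\HH(2K_0)$ holds at some $z'>z$.
\end{lemma}

\begin{proof}
Let $\delta=1/(2\chi^*(z))$. By \eqref{eq:time} with $g=1$, the sum $\sum_\omega w_A(\omega)(1+\delta)^{|\omega|}$ is at most $2\chi^*(z)$, for all $A$ and all starting points. So $\chi^*$ is finite slightly beyond $z$. Also $\jb{\omega_0}\le(1+|\omega|)\jb{\bar\omega}$. Hence, on passing from $z$ to $z'$, the quantity $\jb x^sG_A\jb\cdot^{-s-2}(x)$ increases by at most
\[
 \sum_{\omega:\,\omega_0=x}w_A(\omega)\big((z'/z)^{|\omega|}-1\big)(1+|\omega|)^s .
\]
This tends to zero as $z'\downarrow z$, uniformly in $A$ and $x$.
\end{proof}

\section{A lace expansion with a memory}\label{sec:lace}

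\subsection{Derivation of the expansion}

For a finite set $B$ and a walk $\gamma$ with at least one step, let
\[
 v_B(\gamma)=w(\gamma)\big(u_B(\bar\gamma)-1\big)\prod_{0<i<|\gamma|}u_B(\gamma_i).
\]
A \emph{chain} is a sequence $\bg=(\gamma^0,\dots,\gamma^N)$, $N\ge0$, of self-avoiding walks called \emph{pieces}. Each piece has at least one step and starts where the preceding one ends, and $\gamma^0$ has exactly one step. The trajectory and the weight of the chain are
\[
 \xi=\gamma^0\circ\dots\circ\gamma^N,\qquad
 v(\bg)=\frac zq\prod_{j=1}^Nv_{B_j}(\gamma^j),\quad\text{where }B_j=(\gamma^{j-1})^\circ .
\]
A chain is a \emph{reversal} if $N=1$ and $\gamma^1$ retraces $\gamma^0$. Its weight is then $-(z/q)^2$. All other chains with $N\ge1$ are called \emph{proper}.

Let $\omega$ be a walk with at least one step. Apply \eqref{eq:concat} after its first step, and expand the product using $\prod_ta_t=1+\sum_t(a_t-1)\prod_{t'<t}a_{t'}$. In the term indexed by $t$, apply \eqref{eq:concat} again after $t$ further steps, and repeat. The outcome is
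\begin{equation}\label{eq:expansion}
 w(\omega)=\sum_{\bg,\,\omega':\ \xi\circ\omega'=\omega}v(\bg)\,w(\omega').
\end{equation}
For $x\notin A$ define
\[
 U_A(\xi)=\one_{\{\bar\xi\notin A\}}\prod_{0<i<|\xi|}u_A(\xi_i),\qquad
 \Pi_A(x,y)=\sum_{\bg:\,x\to y,\ N\ge1}v(\bg)\,U_A(\xi).
\]
Let $L_A$ be the operator on functions on $A^c$, extended by zero to $A$, given by
\[
 L_A=e^{-\lambda\theta_A}-zP-\Pi_A .
\]
Multiplying \eqref{eq:expansion} by $\prod_iu_A(\omega_i)$ and summing over $\omega$ shows that $L_AG_A=I$ as formal power series in $z$. The coefficients are operators of finite range and the constant term of $L_A$ is invertible. Hence
\begin{equation}\label{eq:inverse}
 G_AL_A=L_AG_A=I .
\end{equation}
These identities hold on bounded functions whenever $\chi^*(z)<\infty$ and the sums defining $\Pi_A1$ converge absolutely and uniformly. We drop the subscript when $A=\emptyset$, and write $\Pi(y)=\Pi(o,y)$.

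\subsection{Diagrammatic bounds}

\emph{From here to the end of Section~\ref{sec:supersol} we assume that $z_0\le z\le2$ and that $\HH(2K_0)$ holds at $z$.} For every finite set $B$,
\begin{equation}\label{eq:theta}
 \theta_B=\frac1q\sum_{b\in B}\one_{\{\cdot\sim b\}}\le\frac Cq\sum_{b\in B}\jb{\cdot-b}^{-42},
 \qquad\text{so}\qquad \GG^j\theta_B\le\frac{C|B|}q\quad(j\le20).
\end{equation}

Consider a piece $\gamma$ that starts at $a\notin B$, and a memory $A$ disjoint from $B\cup\{a\}$. Write
\[
 v_{A,B}(\gamma)=|v_B(\gamma)|\prod_{i\ge1}u_A(\gamma_i).
\]
The \emph{body} of $\gamma$ is $\gamma$ itself if $\bar\gamma\notin B$, and is $\gamma$ without its last step if $\bar\gamma\in B$. In both cases the body contains $\gamma^\circ$. For every walk $\eta$ from $a$,
\begin{equation}\label{eq:body}
 \sum_{\gamma\text{ with body }\eta}v_{A,B}(\gamma)\le C\,w_{A\cup B}(\eta)\,\theta_B(\bar\eta).
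\end{equation}
Indeed, the term $\gamma=\eta$ is bounded using \eqref{eq:u}. There are $q\theta_B(\bar\eta)$ other terms, and in each of them the extra step has weight at most $C/q$.

If a chain starts outside $A$ and $U_A(\xi)\ne0$, then each $B_j$ is disjoint from $A$. So \eqref{eq:body} applies to the pieces $\gamma^1,\dots,\gamma^N$. We always sum over the pieces from last to first.

\begin{proposition}\label{prop:diagrams}
For every memory $A$ and every $x\notin A$,
\[
 \sum_{\bg\text{ proper, from }x}|v(\bg)|\,U_A(\xi)\Big((|\xi|+1)^6+\jb{\bar\xi-x}^{44}\Big)\le Cq^{-2}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:body}, \eqref{eq:time} and \eqref{eq:theta},
\begin{equation}\label{eq:piece}
 \sum_\gamma v_{A,B}(\gamma)(|\gamma|+1)^7\le C|B|/q .
\end{equation}
Now $|B_{j+1}|=|\gamma^j|$ and $|\xi|+1\le\prod_j(|\gamma^j|+1)$. So chains with a given $N$ contribute at most $(C/q)^N$ to the first term. This suffices for $N\ge2$.

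Let $N=1$, so that $B_1=\{x\}$. The body of $\gamma^1$ contributes only if it ends next to $x$, and it starts next to $x$. As the chain is proper and $\Z^d$ is bipartite, the body has at least two steps. Two distinct sites are joined by at most two walks of two steps, and each step has weight at most $C/q$. Summing over the last two steps of the body therefore replaces
\begin{equation}\label{eq:laststeps}
 \theta_{B_1}\qquad\text{by}\qquad Cq^{-2}\one_{\{|\cdot-x|\le3\}}
\end{equation}
in the argument leading to \eqref{eq:piece}. This gives the bound $Cq^{-2}$ for the first term. It does so for the second as well, since $|\bar\xi-x|\le1$ when $N=1$.

It remains to treat the second term for $N\ge2$. For a piece $\gamma$ put
\[
 \Delta(\gamma)=\jb{\bar\gamma-\gamma_0},\qquad Y_t(\gamma)=\sum_{y\in\gamma^\circ}\jb{y-\bar\gamma}^{-t}.
\]
Let $\gamma'$ be the preceding piece, with endpoint $a$, and let $B=(\gamma')^\circ$. For $r\in\{0,44\}$ and $t\in\{-4,34,40\}$ we claim that
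\begin{align}
 \sum_\gamma v_{A,B}(\gamma)\Delta(\gamma)^r&\le\frac Cq\,Y_{40-r}(\gamma'),\label{eq:Y1}\\
 \sum_\gamma v_{A,B}(\gamma)\Delta(\gamma)^rY_t(\gamma)&\le\frac Cq\,Y_{t'-r}(\gamma'),\qquad t'=\min\{40,t+38\}.\label{eq:Y2}
\end{align}
Apply \eqref{eq:body} and write $\theta_B$ as a sum over $b\in B$. In the term indexed by $b$ we have $|\bar\gamma-b|\le2$, so $\bar\gamma$ may be replaced by $b$ in $\Delta$ and $Y_t$ at the cost of a constant. Then \eqref{eq:Y1} follows from $\GG\jb{\cdot-b}^{-42}\le C\jb{\cdot-b}^{-40}$. In \eqref{eq:Y2}, the inequality \eqref{eq:mark} bounds the term indexed by $b$ by
\[
 \frac Cq\jb{a-b}^r\,\GG\big(\jb{\cdot-b}^{-t-40}\big)(a)\le\frac Cq\jb{a-b}^{r-t'} .
\]
This proves the claim.

We have $\jb{\bar\xi-x}^{44}\le(N+1)^{44}\sum_j\Delta(\gamma^j)^{44}$. Fix $j$, and sum over the pieces using \eqref{eq:Y1} and \eqref{eq:Y2}, with $r=44$ for $\gamma^j$ and $r=0$ for the others. The index of $Y$ is $40$ until $\gamma^j$ is summed. It then becomes $-4$, then $34$, and is $40$ from then on. Since $Y_t(\gamma^0)\le C$, the total is at most $(N+1)^{45}(C/q)^N$. Summing over $N\ge2$ completes the proof.
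\end{proof}

In particular \eqref{eq:inverse} holds on bounded functions. Applying it to the constant function, and adding the reversals, we find
\begin{equation}\label{eq:mass}
 \chi(z)^{-1}=L1=1-z+z^2/q+O(q^{-2}).
\end{equation}

\subsection{The effect of the memory}

We now bound the difference between $\Pi_A$ and $\Pi$ by a fixed kernel applied to $\one_A$. A function on $\Z^d$ is called \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates.

\begin{proposition}\label{prop:Xi}
There is a symmetric $\Xi\ge0$ with $\sum_y\Xi(y)\jb y^4\le Cq^{-2}$ such that, for every $A$ and every $x\notin A$,
\[
 \sum_{\bg\text{ from }x,\ N\ge1}|v(\bg)|\,|U_A(\xi)-1|\le\sum_y\Xi(y)\one_A(x+y)+\frac4q(P+2P^2)\one_A(x).
\]
\end{proposition}

\begin{proof}
The reversals contribute $(z^2/q)P|u_A-1|(x)$, which \eqref{eq:u} bounds by the last term. For a proper chain, telescoping gives
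\[
 |U_A(\xi)-1|\le\sum_{i\ge1}\one_A(\xi_i)+\one_{\{\xi\cap A=\emptyset\}}\sum_{0<i<|\xi|}2\theta_A(\xi_i)\prod_{i<l<|\xi|}u_A(\xi_l).
\]
Let $\Xi_1(y)=\sum|v(\bg)|\,\#\{i\ge1:\xi_i=y\}$, summed over proper chains from $o$. Proposition~\ref{prop:diagrams} gives $\sum_y\Xi_1(y)\jb y^4\le Cq^{-2}$.

A time $0<i<|\xi|$ determines a \emph{prefix} $(\gamma^0,\dots,\gamma^{j-1},\eta')$ with $i$ steps in all. Here $j\ge1$, and $\eta'$ is an initial part of $\gamma^j$, possibly with no steps, other than $\gamma^j$ itself. Define
\[
 \Xi_2(y)=\sum_{\text{prefixes from $o$ to }y}\ \sup_A\ \sum_{\bg}|v(\bg)|\prod_{i<l<|\xi|}u_A(\xi_l),
\]
where the inner sum is over the proper chains that extend the prefix and avoid $A$. Then $\Xi=\Xi_1+2P\Xi_2$ is symmetric and satisfies the required inequality. It remains to bound the fourth moment of $\Xi_2$. We use
\[
 \jb y\le(|\eta'|+1)\prod_{l<j}(|\gamma^l|+1).
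\]

Fix a prefix and a memory $A$. If there are pieces after $\gamma^j$, then \eqref{eq:piece} bounds the sum over them by $C|\gamma^j|/q$. The body of $\gamma^j$ has the form $\eta'\circ\eta''$. By \eqref{eq:concat} and the proof of \eqref{eq:body}, the weight attached to this body is at most
\[
 C\,w_{B_j}(\eta')\;w_{A\cup B_j\cup(\eta')^\circ}(\eta'')\;\theta_{B_j}(\bar\eta'').
\]
By \eqref{eq:time}, the sum over $\eta''$ with a factor $|\eta''|+1$ is at most $Cw_{B_j}(\eta')\,\GG^2\theta_{B_j}(\bar\eta')$. This bound does not involve $A$, so it also bounds the supremum. The sum over $\eta'$ with a factor $(|\eta'|+1)^5$ is then at most $C\GG^8\theta_{B_j}\le C|B_j|/q$. The earlier pieces are summed by \eqref{eq:piece}. Thus every piece other than $\gamma^0$ yields a factor $C/q$, and chains with $N\ge2$ contribute $O(q^{-2})$.

Finally let $N=1$. If $|\eta''|\ge2$, we repeat the last argument with the replacement \eqref{eq:laststeps}. If $|\eta''|\le1$, then $|y|\le2$ and the product of the factors $u_A$ is bounded, so Proposition~\ref{prop:diagrams} with empty memory applies. Both contributions are $O(q^{-2})$.
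\end{proof}

\section{The extended phase: proof of Theorem~\ref{thm:coil}}\label{sec:coil}

\subsection{Deconvolution}

Let $\|f\|_R=\sup_x|f(x)|/\varphi_R(x)$, and use the same notation for the corresponding operator norm. Let $\mu_yf(x)$ be the average of $f(x+y')$ over the images $y'$ of $y$ under permutations and sign changes.

\begin{lemma}\label{lem:deconv}
For $R\ge M$ we have $\|G(1-P)\|_R\le C$. If also $R\ge|y|$, then
\[
 \|G(\mu_y-P)\|_R\le Cd\jb y^4 .
\]
\end{lemma}

\begin{proof}
Let $\tau_i$ be the unit shift in direction $i$, and let $T_i=\frac12(1-\tau_i)(1-\tau_i^{-1})$. Then $1-P=d^{-1}\sum_iT_i$. Define $Q_y$ by
\[
 \mu_y=1-|y|^2(1-P)+Q_y .
\]
We first show that
\begin{equation}\label{eq:Q}
 Q_y=\sum_{i,i'}\nu_{ii'}T_iT_{i'},
\end{equation}
where the $\nu_{ii'}$ are non-negative convolution kernels, supported in the ball of radius $|y|$, whose masses add up to at most $|y|^4$.

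In one coordinate let $C_j=\frac12(\tau^j+\tau^{-j})$. Then $1-C_j=F_jT$, where $F_j=\sum_{|l|<j}(j-|l|)\tau^l$ is the Fej\'er kernel, of mass $j^2$. Applying this identity to each term of $F_j$ gives $F_j=j^2-E_jT$, with $E_j\ge0$ of mass at most $j^4$. Now $\mu_y$ is the average over permutations of the coordinates of $\prod_i(1-a_i)$, where $a_i=1-C_{|y_i|}$ acts in coordinate $i$. The identity
\[
 \prod_i(1-a_i)=1-\sum_ia_i+\sum_{i<i'}a_ia_{i'}\prod_{l<i}(1-a_l)
\]
then yields \eqref{eq:Q}, because $\sum_iy_i^2T_i$ averages to $|y|^2(1-P)$.

Next we show that
\begin{equation}\label{eq:heat}
 \|T_iT_{i'}e^{-t(1-P)}\|_R\le C\min\{1,(d/t)^2\}.
\end{equation}
By Lemma~\ref{lem:test}, the semigroup does not increase $\varphi_R$ or $\varphi_R^2$. With \eqref{eq:shift} this gives the bound $C$. The kernel of the semigroup is the law of a vector whose coordinates are differences of independent Poisson variables of mean $\nu=t/2d$. The Poisson mass function $\pi$ satisfies
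\[
 \sum_n\frac{\big((1-\tau)^j\pi(n)\big)^2}{\pi(n)}=\frac{j!}{\nu^j}\qquad(j=1,2),
\]
where $\tau\pi(n)=\pi(n-1)$. Applying $T_iT_{i'}$ therefore amounts to multiplying the joint law of the Poisson variables by a function whose $L^2$ norm is at most $\nu^{-2}$. The Cauchy--Schwarz inequality and $e^{-t(1-P)}\varphi_R^2\le\varphi_R^2$ give \eqref{eq:heat}.

Since $\Pi$ is symmetric, \eqref{eq:mass} allows us to write
\begin{equation}\label{eq:sigma}
 L=\chi^{-1}+\sigma^2(1-P)-\sum_{y\ne o}\Pi(y)Q_y,\qquad
 \sigma^2=z+\sum_y|y|^2\Pi(y)=z+O(q^{-2}).
\end{equation}
Let
\[
 \mathcal S=\big(\chi^{-1}+\sigma^2(1-P)\big)^{-1}=\int_0^\infty e^{-t/\chi}e^{-\sigma^2t(1-P)}\,dt .
\]
Then $\|\mathcal S\|_R\le\chi$, and hence $\|\mathcal S(1-P)\|_R\le2/\sigma^2\le4$. By \eqref{eq:Q}, \eqref{eq:heat} and \eqref{eq:shift},
\[
 \|\mathcal SQ_y\|_R\le Cd\,|y|^4(1+|y|/R)^s .
\]
Only proper chains contribute to $\Pi(y)$ for $y\ne o$. So Proposition~\ref{prop:diagrams} shows that $\mathcal R=\sum_{y\neq o}\Pi(y)\mathcal SQ_y$ has $\|\mathcal R\|_R\le Cdq^{-2}\le\frac12$. The lemma follows from $G=(1-\mathcal R)^{-1}\mathcal S$ and $\mu_y-P=(1-|y|^2)(1-P)+Q_y$.
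\end{proof}

\subsection{The supersolution}\label{sec:supersol}

\begin{proposition}\label{prop:improve}
If $z_0\le z\le2$ and $\HH(2K_0)$ holds at $z$, then $\HH(K_0)$ holds at $z$. Moreover $\chi^*(z)\le(1+C/d)\chi(z)$ and $z\le1+C/d$.
\end{proposition}

\begin{proof}
The last assertion follows from \eqref{eq:mass}. Fix $s\in\{0,2,\dots,40\}$ and a memory $A$. Recall that $\varphi=\varphi_M$, and put
\[
 f=\one_A\varphi,\qquad f_y=\one_A\varphi_{\max\{M,|y|\}}\le f .
\]
With $C_1=2^{42}5^{20}$, define
\[
 h=\varphi+c,\qquad
 c=C_1\sum_y\Xi(y)\,G(\mu_y-P)f_y+\frac{8C_1}q\,G(P^2-P)f .
\]
Lemma~\ref{lem:deconv} and Proposition~\ref{prop:Xi} give
\begin{equation}\label{eq:c}
 |c|\le C\varphi/d .
\end{equation}
On $A^c$ we have
\begin{equation}\label{eq:LAh}
 L_A(h\one_{A^c})=L\varphi+Lc+\Big[zP(\one_Ah)-(1-e^{-\lambda\theta_A})h\Big]-(\Pi_A-\Pi)h .
\end{equation}
We bound the four terms in turn. It is convenient to write
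\[
 \mathcal E(x)=\sum_y\Xi(y)f_y(x+y)+\frac8qP^2f(x),\qquad \kappa(x)=\one_{\{s>0\}}\jb x^{-s-2}.
\]

\emph{First term.} By symmetry,
\[
 L\varphi(x)=\chi^{-1}\varphi(x)+z(1-P)\varphi(x)-\frac12\sum_{y\neq o}\Pi(y)\big(\varphi(x+y)+\varphi(x-y)-2\varphi(x)\big).
\]
The second difference is at most $C\jb y^{42}\kappa(x)$ in size. This follows from Taylor's theorem if $|y|\le|x|/2$, and from $\varphi\le1$ otherwise. By \eqref{eq:super} and Proposition~\ref{prop:diagrams},
\[
 L\varphi\ge\chi^{-1}\varphi+\big(\tfrac14M^{-42}-Cq^{-2}\big)\kappa .
\]

\emph{Second term.} We have $LG=I$, the kernel $\Xi$ is symmetric, and $f_y$ depends on $y$ only through $|y|$. Hence
\[
 Lc\ge C_1\mathcal E-\frac CqPf .
\]

\emph{Third term.} This is where $\lambda<1$ is used. By \eqref{eq:c} and \eqref{eq:flat} the term is at least
\[
 \Big(z_0(1-C/d)-\lambda(1+\eps/4)(1+C/d)\Big)Pf\ge\frac\eps2Pf .
\]

\emph{Fourth term.} We claim that
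\begin{equation}\label{eq:error}
 |(\Pi_A-\Pi)h|\le C_1\mathcal E+\frac CqPf+Cq^{-2}\kappa .
\end{equation}
At $x$, the left-hand side is at most $2\sum_{\bg}|v(\bg)|\,|U_A(\xi)-1|\,\varphi(\bar\xi)$. If $s=0$, the claim is immediate from Proposition~\ref{prop:Xi}. Let $s>0$. Chains with $|\bar\xi-x|>|x|/2$ are proper, and they contribute at most $Cq^{-2}\jb x^{-44}$ by Proposition~\ref{prop:diagrams}, applied to both $A$ and $\emptyset$. The other chains have $\varphi(\bar\xi)\le2^s\varphi(x)$. By Proposition~\ref{prop:Xi} they contribute at most
\[
 2^{s+1}\varphi(x)\Big(\sum_y\Xi(y)\one_A(x+y)+\frac4q(P+2P^2)\one_A(x)\Big).
\]
If $|y|\le|x|$ then $\varphi(x)\one_A(x+y)\le5^{s/2}f_y(x+y)$. The terms with $|y|>|x|$ add up to at most $Cq^{-2}\varphi(x)\jb x^{-4}$. Finally $\varphi\,P^j\one_A\le2P^jf$ for $j=1,2$, by \eqref{eq:shift}. This proves \eqref{eq:error}.

Insert the four bounds in \eqref{eq:LAh}. The terms $C_1\mathcal E$ cancel, and $\frac\eps2Pf$ absorbs the multiples of $Pf/q$. Therefore
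\[
 L_A(h\one_{A^c})\ge\chi^{-1}\varphi+\tfrac18M^{-42}\kappa\qquad\text{on }A^c .
\]
Now apply the positive operator $G_A$. By \eqref{eq:inverse} and \eqref{eq:c},
\[
 G_A\big(\chi^{-1}\varphi+\tfrac18M^{-42}\kappa\big)\le(1+C/d)\varphi .
\]
For $s=0$ this is the bound on $\chi^*$. For $s>0$ it gives $G_A\jb\cdot^{-s-2}\le16M^{42}\jb\cdot^{-s}$. Since $A$ was arbitrary, $\HH(K_0)$ holds.
\end{proof}

\subsection{Reaching the critical point}

\begin{proposition}\label{prop:critical}
$\HH(K_0)$ holds for all $z<z_c$, and $\chi(z)\to\infty$ as $z\uparrow z_c$. Moreover $z_c=1+1/q+O(q^{-2})$.
\end{proposition}

\begin{proof}
Let $z_*$ be the supremum of the $z$ at which $\HH(K_0)$ holds. By Lemma~\ref{lem:start} and Proposition~\ref{prop:improve}, $z_0\le z_*\le1+C/d$. Suppose that $\chi(z_*)<\infty$. Proposition~\ref{prop:improve} and monotone convergence then show that $\HH(K_0)$ holds at $z_*$. By Lemma~\ref{lem:open} and Proposition~\ref{prop:improve} it holds at a larger value of $z$, which is a contradiction. So $\chi(z_*)=\infty$, and $z_*=z_c$. Letting $z\uparrow z_c$ in \eqref{eq:mass} gives the value of $z_c$.
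\end{proof}

Theorem~\ref{thm:repulsion}(1) follows from Propositions~\ref{prop:improve} and~\ref{prop:critical}.

\subsection{The scaling limit}

The rest of the argument is of a standard kind; compare \cite[Chapter~6]{MS}.

\begin{proof}[Proof of Theorem~\ref{thm:coil}]
Take $z=z_c$ and $\mu=q/z_c$. Let $c_n(y)$ be the total weight $w$ of $n$-step walks from $o$ to $y$. Let $\pi_n(y)$ be the total weight $v$ of $n$-step chains from $o$ to $y$, including those with $N=0$. Thus $\pi_1$ is the kernel of $z_cP$. Let $\bar\pi_n$ be the sum of $|v|$ over all $n$-step chains from $o$. By monotone convergence, Proposition~\ref{prop:diagrams} with $A=\emptyset$ holds at $z_c$. With \eqref{eq:mass} this gives
\[
 \sum_{n\ge2}n^6\bar\pi_n\le C/q,\qquad\sum_{n,y}\pi_n(y)=1 .
\]

\emph{The endpoint.} Use hats for Fourier transforms; these are real by symmetry. By \eqref{eq:expansion},
\[
 \sum_n\hat c_n(k)\zeta^n=\frac1{1-\sum_n\hat\pi_n(k)\zeta^n}=\frac1{e(k)+(1-\zeta)r_k(\zeta)},
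\]
where $e(k)=1-\sum_n\hat\pi_n(k)$ and $r_k(\zeta)=\sum_{j\ge0}\zeta^j\sum_{n>j}\hat\pi_n(k)$. As $k\to0$ we have $e(k)\sim\sigma^2|k|^2/2d$, with $\sigma^2$ as in \eqref{eq:sigma}.

Consider the Banach algebra of power series with norm $\sum_j(1+j)|a_j|$. For small $k$, the series $r_k$ is within $O(1/q)$ of $1$ in this algebra. So $g_k=1/r_k$ is too, and it depends continuously on $k$. Write $g_k(\zeta)=g_k(1)+(1-\zeta)\tilde g_k(\zeta)$, so that the coefficients of $\tilde g_k$ are bounded in $\ell^1$. With $p=(1+e(k)g_k(1))^{-1}\in(0,1]$,
\[
 \sum_n\hat c_n(k)\zeta^n=\frac{p\,g_k(\zeta)}{1-p\zeta}\Big(1+e(k)\,p\,\tilde g_k(\zeta)\frac{1-\zeta}{1-p\zeta}\Big)^{-1}.
\]
The coefficients of $(1-\zeta)/(1-p\zeta)$ have $\ell^1$ norm at most $2$. The last factor is therefore $1+O(|k|^2)$ in $\ell^1$. Set $\alpha=g_0(1)=1/\sum_nn\hat\pi_n(0)$ and $D=\alpha\sigma^2$. Reading off coefficients, we get
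\begin{equation}\label{eq:clt}
 \hat c_{n'}(k/\sqrt n)\to\alpha\,e^{-tD|k|^2/2d}\qquad\text{if }n\to\infty\text{ and }n'/n\to t>0 .
\end{equation}
The case $k=0$ is $Z_n\sim\alpha\mu^n$. In particular $\hat c_n(0)$ is bounded above and away from zero.

Let constants now depend on $d$. Differentiate the generating function four times in one component of $k$, at $k=0$. The odd derivatives of $\hat\pi_n$ vanish there, so the result involves only the square and the cube of $\sum_n\hat c_n(0)\zeta^n$, each multiplied by a series with summable coefficients. Hence
\begin{equation}\label{eq:fourth}
 \sum_y|y|^4c_n(y)\le C(1+n)^2 .
\end{equation}

\emph{The path.} Iterating \eqref{eq:expansion} writes $w(\omega)$ as a sum, over the decompositions of $\omega$ into consecutive chains, of the product of their weights. Given finitely many marked steps, single out the chains that contain them. The chains in each remaining gap sum to a factor $c_{n'}$, where $n'$ is the length of the gap. A chain with $j$ steps can contain a given step in at most $j$ ways.

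Fix $0=t_0<t_1<\dots<t_l=1$ and mark the steps $\lfloor nt_i\rfloor$ for $0<i<l$. Consider the joint characteristic function of the $l$ rescaled increments. Terms in which a marked chain has more than $n^{1/4}$ steps contribute $o(1)$, since $\sum_jj\bar\pi_j<\infty$. In the other terms the displacements of the marked chains are negligible. Each marked chain gives a factor tending to $\sum_jj\hat\pi_j(0)=1/\alpha$, and each of the $l$ gaps gives a factor as in \eqref{eq:clt}. After division by $\hat c_n(0)\to\alpha$, we obtain the Brownian finite-dimensional distributions.

Next let $i<j$, and mark the steps $i+1$ and $j$. Then $|\omega_j-\omega_i|$ is at most the total length of the marked chains plus the displacement across the gap between them, if there is one. From \eqref{eq:fourth} and $\sum_nn^5\bar\pi_n<\infty$ we get $\EE_{n,\beta}|\omega_j-\omega_i|^4\le C(j-i)^2$. This gives tightness, and also the uniform integrability needed for $\EE_{n,\beta}|\omega_n|^2\sim Dn$.

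\emph{Contacts.} Let $\beta'=\beta+\eps/2q$, and apply what we have proved with $\eps/2$ in place of $\eps$. The two growth rates are both $q-1+O(1/q)$. By Jensen's inequality,
\[
 \frac\eps{2q}\,\EE_{n,\beta}\,m(\omega)\le\log\frac{Z_n(\beta')}{Z_n(\beta)}=O(nq^{-2})+O(1),
\]
with constants depending only on $\eps$. This proves (3).
\end{proof}

\section{The Flory--Huggins free energy}\label{sec:FH}

In this section $\lambda\ge0$ is arbitrary and fixed, $\beta=\lambda/q$, and $o(1)$ refers to $d\to\infty$. For a finite set $S$, let $E(S)$ be the number of lattice edges with both ends in $S$. If $S$ is the vertex set of $\omega\in\Gamma_n$, then $m(\omega)=E(S)-n$.

\subsection{Upper bound}

We include an extra factor that will be used for Theorem~\ref{thm:dense}.

\begin{proposition}\label{prop:upper}
With $S$ the vertex set of $\omega$,
\[
 \limsup_{n\to\infty}\frac1n\log\sum_{\omega\in\Gamma_n}\exp\Big(\beta m(\omega)+\frac\lambda8\big\|P\one_S-P^2\one_S\big\|_2^2\Big)\le\log q+\Phi(\lambda)+o(1).
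\]
\end{proposition}

\begin{proof}
Fix $\eta\le\frac14$ with $1/\eta$ an integer, put $\delta=\eta^2$, and let $d$ be large in terms of $\eta$. Write $N=n+1$, $\theta=P\one_S$ and $\theta'=P^2\one_S$. Then $\sum\theta=\sum\theta'=N$.

\emph{Step 1: a code for the local densities.} Let $T$ contain each point of $S$ independently with probability $q^{-1/2}$. The entries of $P$ and $P^2$ are at most $1/q$. So $q^{1/2}P\one_T(y)$ and $q^{1/2}P^2\one_T(y)$ are unbiased estimates of $\theta(y)$ and $\theta'(y)$, with variances at most $q^{-1/2}\theta(y)$ and $q^{-1/2}\theta'(y)$. Call $y$ \emph{exceptional} if either estimate is off by more than $\delta/2$. By Chebyshev's and Markov's inequalities, we can fix $T$ so that $|T|$ and the number of exceptional sites are both at most $C_\eta Nq^{-1/2}$.

Give each site $y$ a \emph{label} $(a_y,b_y)$ by rounding the two estimates to the nearest points of $\delta\Z\cap[0,1]$. At exceptional sites round the true values instead. Then $|a-\theta|\le\delta$ and $|b-\theta'|\le\delta$ everywhere. Let
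\[
 H=\{y:\max(a_y,b_y)\ge\eta\},\qquad\text{so that}\qquad|H|\le4N/\eta .
\]
For $y\in H$, let $\sigma_y$ be the proportion of the sites with the same label as $y$ that belong to $S$. Choose $\tilde\sigma_y\in\delta\Z\cap[\delta,1-\delta]$, depending only on the label, with $|\tilde\sigma_y-\sigma_y|\le\delta$.

The \emph{code} of $\omega$ consists of the table of values $\tilde\sigma$, together with one entry for each point of $T$ and one for each exceptional site. An entry records the first time $t$ at which the walk is within graph distance $3$ of the point, the position of the point relative to $\omega_t$, and, for an exceptional site, its label. There are at most $C_\eta Nq^3$ possible entries. For large $n$ the number of possible codes is therefore at most
\[
 \exp\big(C_\eta Nq^{-1/2}\log q\big)\le e^{\eta N}.
\]
The code and $\omega_0,\dots,\omega_t$ determine the labels of all neighbours of $\omega_t$.

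\emph{Step 2: a growth process.} Given a code, grow a walk by stepping at time $t$ to an unvisited neighbour $y$ of $\omega_t$ with probability proportional to a rate $p_y$. If $y\notin H$, put $p_y=1/q$. If $y\in H$ and exactly $i$ of its neighbours have been visited, put
\[
 p_y=p_y(i)=\frac{\tilde\sigma_y}{k_y-(i-1)\tilde\sigma_y},\qquad k_y=q(a_y+\delta).
\]
Whenever this recipe fails to produce a positive number, use $1/q$. Each code thus defines a sub-probability measure on $\Gamma_n$. Let $\mathbb Q(\omega)$ be the mass that $\omega$ receives from its own code. Then $\sum_\omega\mathbb Q(\omega)\le e^{\eta N}$.

Along $\omega$ we always have $i\le q\theta(y)\le k_y$, and so $0<p_y(i)\le1/(q\delta^2)$. Since $\log x\le x-1$,
\[
 -\log\mathbb Q(\omega)\le\sum_{t<n}\Big(\sum_{y\sim\omega_t\text{ unvisited}}p_y-1-\log p_{\omega_{t+1}}\Big).
\]
We collect the terms that belong to each site $y$. For $y\in H$ we use
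\[
 \sum_{i\le j}p_y(i)\le-\sum_{i\le j}\log(1-p_y(i))=-\log(1-j\tilde\sigma_y/k_y).
\]
If $y\in H\cap S$ is entered when $j$ of its neighbours have been visited, we apply this with $j-1$ in place of $j$, and the logarithm cancels against the same term in $-\log p_y(j)$. The contribution of $y$ is thus at most
\[
 \begin{cases}
 \theta(y)+\one_S(y)(\log q-1)&y\notin H,\\[2pt]
 -\log(1-\tilde\sigma_y)&y\in H\setminus S,\\[2pt]
 \log q-1+\log\big((a_y+\delta)/\tilde\sigma_y\big)+1/(q\delta^2)&y\in H\cap S.
 \end{cases}
\]
This includes the origin, whose contribution is zero.

On summing over the sites of $H$ with a given label, we may replace $\one_S$ by $\sigma$. Changing $\tilde\sigma$ to $\sigma$ costs a binary relative entropy, which is at most $(\sigma-\tilde\sigma)^2/(\tilde\sigma(1-\tilde\sigma))\le2\delta$ per site. Also $\sigma\log((a+\delta)/\sigma)\le\theta+2\delta-\sigma$. Using $\sum\theta=N$ and $\delta|H|\le4\eta N$, we conclude that
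\begin{equation}\label{eq:entropy}
 -\log\mathbb Q(\omega)\le N\log q-\sum_{y\in H}\big(\sigma_y+(1-\sigma_y)\log(1-\sigma_y)\big)+O(\eta N).
\end{equation}

\emph{Step 3: the energy.} Let $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $\ell^2(H)$, and write $\lesssim$ for an inequality that holds up to an additive error $O(\eta N)$. Put $X=\sum_{\Z^d}\theta^2=\sum_S\theta'$. Off $H$, both $\theta$ and $\theta'$ are at most $2\eta$. Also $P$ is a contraction on $\ell^2$. Hence
\[
 \sum_S\theta\lesssim(\sigma,a),\qquad X\lesssim(\sigma,b),\qquad
 \|a\|^2,\|b\|^2\lesssim X,\qquad\|\theta-\theta'\|_2^2\lesssim\|a-b\|^2 .
\]
From $2X\lesssim\|\sigma\|^2+\|b\|^2-\|\sigma-b\|^2$ we get $X\lesssim\|\sigma\|^2-\|\sigma-b\|^2$. Therefore
\[
 2(\sigma,a)\lesssim\|\sigma\|^2+X-\|\sigma-a\|^2\lesssim2\|\sigma\|^2-\tfrac12\|a-b\|^2 .
\]
Since $\beta m(\omega)\le\beta E(S)=\frac\lambda2\sum_S\theta$, it follows that
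\begin{equation}\label{eq:energy}
 \beta m(\omega)+\frac\lambda8\|\theta-\theta'\|_2^2\lesssim\frac\lambda2\sum_{y\in H}\sigma_y^2 .
\end{equation}

The sum of the right-hand sides of \eqref{eq:entropy} and \eqref{eq:energy} is $N\log q+\sum_H\sigma_y\Psi_\lambda(\sigma_y)+O(\eta N)$. Since $\sum_H\sigma_y\le N$ and $\Phi\ge0$, the summand in the proposition is at most
\[
 \mathbb Q(\omega)\exp\big(N(\log q+\Phi(\lambda)+O(\eta))\big).
\]
Sum over $\omega$ and let $\eta\to0$.
\end{proof}

\subsection{Lower bound}

We use the theorem of Egorychev \cite{Eg} and Falikman \cite{Fa}: a doubly stochastic $n\times n$ matrix has permanent at least $n!/n^n\ge e^{-n}$.

Fix $\rho\in(0,1)$, and let $\Lambda=\{1,\dots,d\}^{d-2}\subset\Z^{d-2}$ and $V=|\Lambda|$. A \emph{cycle system} is a set of vertex-disjoint oriented lattice cycles in $\Lambda$, each of length at least $\sqrt q$.

\begin{lemma}\label{lem:cycles}
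For some $n'=(\rho+o(1))V$ there are at least
\[
 q^{n'}\exp\Big(-V\big(\rho+(1-\rho)\log(1-\rho)+o(1)\big)\Big)
\]
cycle systems whose vertex set $S'$ has $|S'|=n'$ and $E(S')\ge(\rho^2/2-o(1))qV$.
\end{lemma}

\begin{proof}
Let $S$ contain each vertex of $\Lambda$ independently with probability $\rho$, and let $\delta=d^{-1/4}$. Call a vertex \emph{typical} if its number of neighbours in $S$ lies between $(1-\delta)\rho q$ and $(1+\delta)\rho q$. The mean degree in $\Lambda$ is $q-O(1)$. By Chebyshev's and Markov's inequalities, with probability $1-o(1)$ we have $|S|=(\rho+o(1))V$ and all but $o(V)$ vertices are typical. So at least $e^{V(h(\rho)-o(1))}$ sets $S$ have these two properties, where $h$ is the binary entropy. For these sets $E(S)=(\rho^2/2+o(1))qV$.

Fix such a set $S$. Define a symmetric stochastic matrix $B$ on $S$ by giving each adjacent pair of typical vertices the entry $1/((1+\delta)\rho q)$, and placing the remaining mass on the diagonal. Then $\operatorname{tr}B=o(V)$.

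A closed walk of length $j$ can be split into pairs of opposite steps, so there are at most $(jq)^{j/2}$ such walks from a given vertex. For $2\le j<\sqrt q$, the total $B$-weight of the cycles of length $j$ through a given vertex is therefore at most $\tau^j$, where $\tau=\rho^{-1}q^{-1/4}$. In the permanent of $B$, let $R$ be the set of vertices that are fixed or lie on such short cycles. Choose the short cycles one at a time, each through the first vertex not yet used; an integer $j$ has at most $2^j$ compositions. If $\mathsf n(S')$ is the number of cycle systems with vertex set $S'$, we obtain
\[
 e^{-|S|}\le\operatorname{per}B\le\sum_{R\subset S}\ \prod_{x\in R}(B_{xx}+2\tau)\ \mathsf n(S\setminus R)\,(\rho q)^{-|S\setminus R|}.
\]
Choose $\iota=o(1)$ with $\operatorname{tr}B+2\tau V\le\iota V$ for all our sets $S$. The sum of the products over the sets $R$ of size $j$ is at most $(\iota V)^j/j!$, and $\mathsf n(S')\le q^{|S'|}$. So the terms with $|R|\ge V/\sqrt{\log(1/\iota)}$ add up to less than $\frac12e^{-V}$. The sum of all the products is at most $e^{\iota V}$. Hence some $S'\subset S$ satisfies
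\[
 |S\setminus S'|=o(V),\qquad\mathsf n(S')\ge(\rho q/e)^{|S'|}e^{-o(V)} .
\]
Each $S'$ arises from at most $e^{o(V)}$ sets $S$, and $E(S')\ge E(S)-o(qV)$. The lemma follows on taking the most common value of $|S'|$, since $h(\rho)+\rho\log\rho=-(1-\rho)\log(1-\rho)$.
\end{proof}

\begin{proposition}\label{prop:lower}
$\fe^-_d(\lambda/q)\ge\log q+\Psi_\lambda(\rho)-o(1)$.
\end{proposition}

\begin{proof}
We turn each cycle system into a single walk by attaching its cycles to a short fixed path.

\emph{The spine.} Let $J=\lfloor q^{1/4}\rfloor$ and $W=\{1,\dots,d+1\}^{d-3}$. Let $W_0$ be the set of $y\in W$ with $\sum_iiy_i\equiv0\pmod J$. Follow a Hamiltonian path of $W$, with the last coordinate of $\Z^{d-2}$ equal to $1$ or $d$. On reaching a point $y\in W_0$, traverse the line $\{y\}\times\{1,\dots,d\}$ from end to end before going on. This defines a self-avoiding walk in $\Z^{d-2}$, the \emph{spine}, of length at most $|W|+d|W_0|=O(V/J)$. Every vertex of $\Lambda$ has at least $d/2J$ neighbours on the spine, not counting the final vertex of the spine.

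Any $j$ cycles of a system contain at least $j\sqrt q/2$ odd vertices. These are adjacent to at least $j\sqrt q\,d/(4Jq)\ge j$ non-final vertices of the spine. By Hall's theorem we can assign distinct non-final even vertices $x$ of the spine to the cycles, so that each $x$ is adjacent to a vertex $y$ of its cycle. Let $x^+$ be the successor of $x$ on the spine, and let $y^-$ be the predecessor of $y$ on the cycle.

\emph{Attaching the cycles.} Write points of $\Z^d$ as $(x;s,t)$ with $x\in\Z^{d-2}$. Place the cycles at $(s,t)=(0,0)$ and the spine at $(s,t)=(1,1)$. For each cycle, replace the step of the spine from $x$ to $x^+$ by the detour
\begin{gather*}
 (x;1,1),\ (x;1,0),\ (y;1,0),\ (y;0,0),\ \dots,\ (y^-;0,0),\ (y^-;0,-1),\ (y;0,-1),\\
 (y;1,-1),\ (y;2,-1),\ (x;2,-1),\ (x;2,0),\ (x;2,1),\ (x^+;2,1),\ (x^+;1,1),
\end{gather*}
where the dots follow the cycle. The vertices $x$ and $y^-$ are even, and their new points use disjoint sets of values of $(s,t)$. The same is true of the odd vertices $y$ and $x^+$. A vertex plays each of the four roles at most once. The result is therefore self-avoiding.

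Add two steps at the start, through $(s,t)=(-1,1),(0,1)$, and two at the end, through $(1,2),(2,2)$. The walk is now a \emph{bridge}: its coordinate $s$ is strictly smallest at the first vertex and is largest at the last. It determines the cycle system, through its intersection with $\{s=t=0\}$. As there are at most $V/\sqrt q$ cycles, its length is $n=n'+O(Vq^{-1/4})$. It has at least $E(S')-n$ contacts.

Let $b_n$ be the contribution of bridges to $Z_n(\beta)$. By Lemma~\ref{lem:cycles}, for some $n$ as above,
\[
 \log b_n\ge n'\log q+V\big(\rho\Psi_\lambda(\rho)-o(1)\big)=n\big(\log q+\Psi_\lambda(\rho)-o(1)\big).
\]
Concatenating bridges destroys no contacts, so $(b_n)$ is supermultiplicative. By Fekete's lemma, $\fe^-_d(\beta)\ge n^{-1}\log b_n$.
\end{proof}

Theorem~\ref{thm:FH} follows from Propositions~\ref{prop:upper} and~\ref{prop:lower}, on taking the supremum over $\rho$.

\subsection{Proofs of Theorems~\ref{thm:dense} and~\ref{thm:repulsion}}

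\begin{proof}[Proof of Theorem~\ref{thm:dense}]
For $|t|<\lambda$, Theorem~\ref{thm:FH} gives
\[
 \limsup_{n\to\infty}\frac1n\log\EE_{n,\beta}\,e^{tm(\omega)/q}\le\Phi(\lambda+t)-\Phi(\lambda)+o(1).
\]
Since $\Phi'(\lambda)=\rho_\lambda/2$, the first claim follows from Markov's inequality with small $t$ of either sign. The second claim with $r=1$ follows from the first, because $\sum_SP\one_S=(m(\omega)+n)/d$.

Let $\eta'>0$. By Proposition~\ref{prop:upper}, Theorem~\ref{thm:FH} and Markov's inequality, for large $d$ we have $\|P\one_S-P^2\one_S\|_2^2\le\eta'|S|$ except with exponentially small probability. On this event, for every $j\ge1$,
\[
 \Big|\sum_S(P^{j+1}\one_S-P^j\one_S)\Big|\le\|P^{j-1}\one_S\|_2\,\|P^2\one_S-P\one_S\|_2\le\sqrt{\eta'}\,|S| .
\]
The case of general $r$ follows on taking $\eta'$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:repulsion}\textup{(2)}]
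By \eqref{eq:Psi}, $\Phi(\lambda)$ is the average of the non-constant function $\lambda s+\log(1-s)$ over $[0,\rho_\lambda]$. So there is a rational $\rho=j/J\in(0,1)$ with
\[
 \lambda\rho+\log(1-\rho)>\Phi(\lambda).
\]
Let $A$ be the set of $x$ for which $\sum_iix_i$ is congruent to one of $1,\dots,j$ modulo $J$. Then $\theta_A=\rho+o(1)$ uniformly, and $A$ is invariant under translation by $e_J$.

Consider walks from $o$ made of blocks of $\lfloor\sqrt d\rfloor$ steps. The last step of each block is $e_J$. The other steps avoid $A$, are not $\pm e_J$, and do not reverse any earlier step of the same block. These walks are self-avoiding, and each unforced step has $q(1-\rho-o(1))$ choices. Replace $A$ by its part within distance $n+1$ of $o$, which is finite. The $n$-step walks then show that
\[
 \chi^*(z)\ge\big(z(1-\rho)e^{\lambda\rho}(1-o(1))\big)^n\qquad\text{for every }n .
\]
By Theorem~\ref{thm:FH}, $z_c=e^{-\Phi(\lambda)+o(1)}$. For large $d$, the expression in parentheses therefore exceeds $1$ at some $z<z_c$.
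\end{proof}

\end{document}
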